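\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}
\swapnumbers

\newtheorem{Prop}{Proposition}[subsection]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{problem}{Virtual smooth rigidity problem}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\theoremstyle{remark}
\newtheorem{Question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\TOP}{\mathrm{Top}}
\newcommand{\TO}{\mathrm{Top}/\mathrm O}
\newcommand{\GO}{\mathrm G/\mathrm O}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\cok}{\mathrm{cok}\,J}
\newcommand{\pr}{\mathrm{pr}}
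\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}

\title[Exotic smoothings that survive in every finite cover]{Exotic smoothings of locally symmetric manifolds\\ that survive in every finite cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{aspherical manifolds, locally symmetric spaces, smoothing theory, finite covers}
\subjclass[2020]{57R55, 57R10, 22E40, 53C35}

\begin{document}

\begin{abstract}
In dimensions at least five, every exotic smoothing of a torus or a nilmanifold becomes standard in a finite cover. We show that this virtual form of smooth rigidity fails for locally symmetric manifolds of non-positive curvature, in every dimension at least $30$. The number of smoothings of one such manifold, no two of which have a common finite cover, can grow doubly exponentially with the dimension.
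\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed locally symmetric manifold of non-positive curvature is rigid in two senses. Geometrically, Mostow's theorem \cite{Mostow} recovers it from its fundamental group, up to rescaling, provided it has no flat or two-dimensional local factors. Topologically, Farrell and Jones \cite{FJ93} showed that in dimensions at least five any closed manifold homotopy equivalent to it is homeomorphic to it.

The smooth category lies between these two, and there rigidity fails. The first examples were the exotic tori, see \cite[Chapter 15A]{Wall}. Farrell and Jones found exotic smoothings of real and complex hyperbolic manifolds \cite{FJ89, FJ94}, Aravinda and Farrell treated Cayley hyperbolic manifolds \cite{AF}, and Okun gave examples of higher rank \cite{Okun}.

These examples are exotic only in a fragile way. An exotic torus is finitely covered by the standard torus. J.~F.~Davis proved the corresponding statement for nilmanifolds of dimension at least five, and this is an ingredient in the global rigidity theorem for higher rank Anosov actions of Fisher, Kalinin, and Spatzier \cite[Appendix]{FKS}. The other examples just mentioned are connected sums $M\#\Sigma$ with a homotopy sphere, and such a sum becomes standard in every cover whose degree is divisible by the order of $\Sigma$. Since smoothings are classified by a space with finite homotopy groups, one might expect finite covers always to have this effect.

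\begin{problem}
Let $M$ be a closed locally symmetric manifold of non-positive curvature, of dimension at least five, and let $N$ be a smooth manifold homeomorphic to $M$. Do $M$ and $N$ have diffeomorphic finite covers?
\end{problem}

Let us call two closed connected smooth manifolds \emph{smoothly commensurable} if they have diffeomorphic finite covers. All covers in this paper are connected. Our main result answers the problem in the negative.

\begin{maintheorem}
For every $n\geq 30$ there are a closed locally symmetric $n$-manifold $M$ of non-positive curvature and a smooth manifold $N$ which is PL homeomorphic to $M$, but not smoothly commensurable with it. If $6$ divides $n$, then $M$ can be taken to be an arithmetic quotient of a bounded symmetric domain.
\end{maintheorem}

As far as we know, these are the first such examples among locally symmetric manifolds. For general aspherical manifolds one has much more freedom, because the reflection group trick allows the fundamental group to be built to order. This is how Davis and Hausmann obtained aspherical manifolds without smooth structures \cite{DH}, and how exotic aspherical $4$-manifolds were found in \cite{DHHRS}. Our fundamental groups are lattices, and in particular residually finite, so there are finite covers of arbitrarily large injectivity radius. None of them removes the exotic structure.

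The failure is also large.

\begin{Thm*}
Let $\delta>0$. For all sufficiently large $k$ there is a closed Hermitian locally symmetric manifold of non-compact type and of dimension $6k$ with at least $2^{2^{(1-\delta)k}}$ smoothings, no two of which are smoothly commensurable.
\end{Thm*}

In combination with the rigidity theorems of Gromov and Siu, the main theorem shows that two kinds of geometric structure can be lost by a change of smoothing, without being regained in any finite cover.

\begin{Cor*}
There is a closed smooth $30$-manifold which is homeomorphic to a non-positively curved smooth projective variety, but none of whose finite covers admits a Riemannian metric of non-positive sectional curvature or a K\"ahler structure.
\end{Cor*}

Our manifolds $M$ are products of at least five irreducible factors of rank two, and possibly a torus. We do not settle the problem for irreducible $M$, nor for $M$ of rank one; see Section \ref{questions}. We now describe the two ingredients of the proof.

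\subsection{A characteristic class for exotic locally symmetric manifolds}

Let $p$ be an odd prime and put $d=p^2-p-1$. The first $p$-torsion in the cokernel of the $J$-homomorphism occurs in degree $2d$, and it gives rise to a class in $H^{2d}(\TO;\F_p)$. By smoothing theory this class can be evaluated on any homeomorphism $f\colon N\to M$ of smooth manifolds. In general the result depends on $f$, and so says nothing about the diffeomorphism type of $N$.

For our locally symmetric manifolds the dependence disappears. Every homotopy equivalence between them is homotopic to a diffeomorphism, and by the block Borel conjecture, which holds in this case, homotopic homeomorphisms are pseudo-isotopic. We obtain a class
\[\eps_p(N)\in H^{2d}(N;\F_p)\]
which depends only on the smooth manifold $N$, is natural for finite covers, and vanishes on $M$. This way of passing from concordance to diffeomorphism is due to Farrell and Jones \cite{FJ89}. We show moreover that every class in the image of the Hurewicz map from stable cohomotopy occurs as $\eps_p(N)$.

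\subsection{Persistent cohomology classes}

It remains to find classes of this kind which are \emph{persistent}, by which we mean non-zero in every finite cover. Deligne \cite{Deligne} discovered that the congruence subgroup property forces certain central extensions of arithmetic groups not to be residually finite, and Raghunathan \cite{Raghunathan} obtained cocompact examples. The Euler class of such an extension has bounded divisibility in finite covers. Dividing it by $p$ as often as possible therefore produces a persistent class of degree two on a locally symmetric $6$-manifold $X$. The dimension of $X$ is small enough for this class to lift to stable cohomotopy, and products of these lifts give persistent classes of degree $2d$ on powers of $X$. For $p=3$ we have $d=5$, which accounts for the dimension $30$.

\subsection*{Organisation of the paper}

Section \ref{sec:smoothings} recalls smoothing theory and constructs smoothings from stable cohomotopy classes. Section \ref{sec:persistent} produces the persistent classes. In Section \ref{sec:block} we prove that $\eps_p$ is a diffeomorphism invariant. Section \ref{sec:examples} deduces the results stated above and lists the cases that remain open.

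\section{Smoothings from stable cohomotopy}\label{sec:smoothings}

In this section $M$ is any closed connected smooth manifold of dimension at least five. Here and in the rest of the paper, $p$ is an odd prime and $d=p^2-p-1$.

\subsection{Recollections on smoothing theory}

A \emph{smoothing} of $M$ is a pair $(N,f)$ consisting of a smooth manifold $N$ and a homeomorphism $f\colon N\to M$. Two smoothings are \emph{concordant} if the smooth structures they induce on $M\times\{0\}$ and $M\times\{1\}$ extend to a smooth structure on $M\times[0,1]$. A smoothing can be pulled back along a smooth finite covering $q\colon M'\to M$, and in particular along a diffeomorphism. We write $q^*(N,f)$ for the result.

\begin{Thm}[Kirby--Siebenmann {\cite[Essays I and IV]{KS}}]\label{KS}
There is a bijection $(N,f)\mapsto a(N,f)$ from the set of concordance classes of smoothings of $M$ to $[M,\TO]$, with the following properties.
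\begin{enumerate}[(i)]
\item The class $a(M,\id)$ is trivial, and $a(q^*(N,f))=q^*a(N,f)$ for every smooth finite covering $q$.
\item If $a(N_0,f_0)=a(N_1,f_1)$, then $N_0$ and $N_1$ are diffeomorphic.
\item If the composite of $a(N,f)$ with $\TO\to\TOP/\mathrm{PL}\simeq K(\Z/2,3)$ is null-homotopic, then $N$ is PL homeomorphic to $M$.
\end{enumerate}
\end{Thm}

The naturality in (i) is immediate from the definition of $a(N,f)$, which compares the two vector bundle structures on the stable tangent microbundle of $M$. The space $\TO$ is simply connected, has finite homotopy groups, and is an infinite loop space \cite{KS, KM, BV}.

\subsection{The universal class}

The following is a standard consequence of the structure of $\GO$ at odd primes.

\begin{Lemma}\label{universal}
There are $\eps_p\in H^{2d}(\TO;\F_p)$ and $\theta\colon S^{2d}\to\TO$ such that $\langle\theta^*\eps_p,[S^{2d}]\rangle=1$.
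\end{Lemma}

\begin{proof}
By Sullivan's splitting \cite[Chapter 5]{MM} there is an equivalence
\[(\GO)_{(p)}\simeq \mathrm{BSO}_{(p)}\times\cok_p,\]
where the homotopy groups of $\cok_p$ are the $p$-primary parts of the cokernel of the $J$-homomorphism. By Toda \cite{Toda}, the first non-zero one is $\Z/p$, in degree $2p(p-1)-2=2d$. By the Hurewicz theorem there is thus a class in $H^{2d}(\cok_p;\F_p)$ taking the value $1$ on a generator $\beta_1$. Let $\eps_p$ be its pullback along $\TO\to\GO\to\cok_p$.

The splitting also gives an element of order $p$ in $\pi_{2d}(\GO)$ which maps to $\beta_1$. The homotopy groups of $\mathrm G/\TOP$ have no odd torsion, so this element vanishes there. It therefore lifts to the required $\theta\in\pi_{2d}(\TO)$.
\end{proof}

For $p=3$, which suffices for the main theorem, one can argue more directly. The groups $\pi_i(\TO)$ have order prime to $3$ for $i<10$, and $\pi_{10}(\TO)\cong\Z/6$ by \cite{KM}. The lemma is then the $3$-local Hurewicz theorem.

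We fix $\eps_p$ and $\theta$ once and for all. For a smoothing $(N,f)$ of $M$ we put
\[\eps_p(N,f)=a(N,f)^*\eps_p\in H^{2d}(M;\F_p).\]
Let $\pi_s^*(M)$ denote unreduced stable cohomotopy, and let $h_p\colon\pi_s^*(M)\to H^*(M;\F_p)$ be the Hurewicz map. It is a natural ring homomorphism.

\begin{Prop}\label{realisation}
For every $v\in\pi_s^{2d}(M)$ there is a smoothing $(N,f)$ of $M$ such that
\[\eps_p(N,f)=h_p(v)\]
and $N$ is PL homeomorphic to $M$.
\end{Prop}

\begin{proof}
Write $QS^{2d}=\Omega^\infty\Sigma^\infty S^{2d}$. This space is $(2d-1)$-connected with $\pi_{2d}=\Z$, so there is a unique class $\iota\in H^{2d}(QS^{2d};\F_p)$ taking the value $1$ on the bottom sphere. If we regard $v$ as a map $M\to QS^{2d}$, then $h_p(v)=v^*\iota$.

As $\TO$ is an infinite loop space, $\theta$ extends to a map $\Theta\colon QS^{2d}\to\TO$. By Lemma \ref{universal} we have $\Theta^*\eps_p=\iota$. Choose $(N,f)$ with $a(N,f)=\Theta\circ v$. Then $\eps_p(N,f)=v^*\iota=h_p(v)$. The last assertion follows from Theorem \ref{KS} (iii), because $H^3(QS^{2d};\Z/2)=0$.
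\end{proof}

\subsection{Comparison with tori and nilmanifolds}

To show what has to be overcome, we recall why virtual smooth rigidity holds in the classical cases. The argument is the one used in \cite[Appendix]{FKS}, and is not needed in the sequel.

\begin{Prop}\label{good}
Suppose that every cohomology class of positive degree with finite constant coefficients, on every finite cover of $M$, vanishes in some further finite cover. Then every smooth manifold homeomorphic to $M$ is smoothly commensurable with $M$.
\end{Prop}

\begin{proof}
Suppose that the pullback of $a(N,f)$ to a finite cover $M'$ lifts to the $(i-1)$-connected cover of $\TO$. The obstruction to lifting it to the $i$-connected cover lies in $H^i(M';\pi_i(\TO))$, and so vanishes in a further finite cover. Once $i>\dim M$, the map is null-homotopic. Now apply Theorem \ref{KS} (i) and (ii).
\end{proof}

\section{Persistent cohomology classes}\label{sec:persistent}

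We now construct locally symmetric manifolds for which the hypothesis of Proposition \ref{good} fails, and fails for classes to which Proposition \ref{realisation} applies.

\subsection{Persistence and products}

\begin{Def}
Let $Y$ be a closed connected manifold. A class $y\in H^*(Y;\F_p)$ is \emph{persistent} if its pullback to every finite cover of $Y$ is non-zero.
\end{Def}

The pullback of a persistent class to a finite cover is again persistent.

\begin{Lemma}\label{products}
If $y_i\in H^*(Y_i;\F_p)$ is persistent for $i=1,\dots,r$, then so is the cross product $y_1\times\dots\times y_r$.
\end{Lemma}

\begin{proof}
A subgroup $\Lambda$ of finite index in $\prod_i\pi_1(Y_i)$ contains $\prod_i(\Lambda\cap\pi_1(Y_i))$. Hence every finite cover of $\prod_iY_i$ is covered by a product of finite covers of the $Y_i$. There the class is a cross product of non-zero classes with coefficients in a field, and so is non-zero by the K\"unneth theorem.
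\end{proof}

\subsection{Cocompact lattices in $\Spin(3,2)$}\label{lattice}

The Lie group $\Spin(3,2)\cong\mathrm{Sp}_4(\R)$ has infinite cyclic fundamental group. Its symmetric space $D$ is the Siegel upper half-space of genus two. This is an irreducible bounded symmetric domain of real dimension $6$ and rank $2$. Our only arithmetic input is the following cocompact version of Deligne's theorem. It is also the starting point of Toledo's construction of projective varieties whose fundamental groups are not residually finite \cite{Toledo}.

\begin{Thm}[Raghunathan \cite{Raghunathan}]\label{Rag}
There is a cocompact arithmetic lattice in $\Spin(3,2)$ whose preimage in the universal covering group is not residually finite.
\end{Thm}

The conclusion passes to subgroups of finite index, so we may fix such a lattice $\Gamma_0$ which is torsion-free. Put $X_0=\Gamma_0\backslash D$. This is a closed oriented aspherical $6$-manifold, and a smooth projective variety. Let $\omega\in H^2(X_0;\Z)$ be the class of the central extension
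\[1\lra\Z\lra\widetilde\Gamma_0\lra\Gamma_0\lra1\]
given by the preimage of $\Gamma_0$.

\begin{Prop}\label{degree two}
There are a finite cover $X_1$ of $X_0$ and a class $z\in H^2(X_1;\Z)$ whose reduction modulo $p$ is persistent.
\end{Prop}

\begin{proof}
Consider the intersection of all subgroups of finite index in $\widetilde\Gamma_0$. It is non-trivial by Theorem \ref{Rag}, and it lies in the central subgroup $\Z$ because $\Gamma_0$ is residually finite. So it equals $m\Z$ for some $m>0$.

Suppose that the restriction of $\omega$ to a subgroup $\Gamma\leq\Gamma_0$ of finite index is divisible by an integer $l>0$. Let $\widetilde\Gamma$ be the preimage of $\Gamma$. The extension
\[1\lra\Z/l\lra\widetilde\Gamma/l\Z\lra\Gamma\lra1\]
is classified by the reduction of $\omega|_\Gamma$ modulo $l$, and therefore splits. The preimage in $\widetilde\Gamma$ of the image of a splitting has finite index in $\widetilde\Gamma_0$, and it meets $\Z$ in $l\Z$. Thus $l$ divides $m$.

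Consequently there is a largest integer $e\geq0$ for which the pullback of $\omega$ to some finite cover $X_1$ has the form $p^ez$, with $z\in H^2(X_1;\Z)$. If the reduction of $z$ vanished in a finite cover of $X_1$, then $z$ would be divisible by $p$ there, by the Bockstein sequence. This contradicts the choice of $e$.
\end{proof}

\subsection{Lifting to stable cohomotopy}

\begin{Prop}\label{spherical}
There are a finite cover $X$ of $X_0$ and a class $u\in\pi_s^2(X)$ such that $h_p(u)$ is persistent.
\end{Prop}

\begin{proof}
Let $X_1$ and $z$ be as in Proposition \ref{degree two}. For a finite cover $X$ of $X_1$ consider the Atiyah--Hirzebruch spectral sequence
\[E_2^{s,t}=H^s(X;\pi^s_{-t}\otimes\Z_{(p)})\Longrightarrow\pi_s^{s+t}(X)\otimes\Z_{(p)}.\]
We claim that $X$ can be chosen so that the pullback of $z$ is a permanent cycle in $E_2^{2,0}$.

The $r$-th differential on this class takes values in a subquotient of $H^{2+r}(X;\pi^s_{r-1}\otimes\Z_{(p)})$. We have $\dim X=6$, and $\pi_i^s\otimes\Z_{(p)}=0$ for $0<i<2p-3$. If $p\geq5$, all these groups vanish, and we take $X=X_1$.

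If $p=3$, the only possible differential is $d_4(z)\in H^6(X;\Z/3)$. It is natural in $X$. A covering of closed oriented $6$-manifolds acts on $H^6$ by multiplication with its degree, so it suffices to choose $X\to X_1$ of degree divisible by $3$. To see that this is possible, embed a subgroup of finite index of the arithmetic group $\pi_1(X_1)$ in some $\mathrm{GL}_N(\Z)$, and intersect it with the principal congruence subgroups of level $3^i$, $i\geq1$. This gives a descending chain of subgroups of finite index with trivial intersection, whose successive quotients are $3$-groups. Since $\pi_1(X_1)$ is infinite, one of these quotients is non-trivial. This proves the claim.

It follows that the pullback of $z$ lies in the image of $\pi_s^2(X)\otimes\Z_{(p)}\to H^2(X;\Z_{(p)})$. Clearing denominators, we find $u\in\pi_s^2(X)$ such that $h_p(u)$ is a non-zero scalar multiple of the reduction of this pullback. Hence $h_p(u)$ is persistent.
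\end{proof}

\section{Block homeomorphisms and diffeomorphism invariance}\label{sec:block}

The results obtained so far give smoothings that are not \emph{concordant} to the standard one in any finite cover. In this section we remove the dependence on the chosen homeomorphism.

\subsection{Standard manifolds}

\begin{Def}
A \emph{standard manifold} is a finite cover of $X_0^k\times T^j$, for some $k\geq1$ and $j\geq0$. For a subset $S\subseteq\{1,\dots,k\}$, an \emph{$S$-leaf} of such a manifold is the image of a slice $D^S\times\{*\}$ of its universal cover $D^k\times\R^j$.
\end{Def}

Standard manifolds are closed, locally symmetric, non-positively curved, and of dimension at least six. Their $S$-leaves are closed submanifolds. The first of the two rigidity properties we need is a form of Mostow's theorem.

\begin{Lemma}\label{Mostow}
Every homotopy equivalence $M_0\to M_1$ between standard manifolds is homotopic to a diffeomorphism $\varphi$ with the following property: there is a permutation $\sigma$ such that, for every $S$, the map $\varphi$ carries the $S$-leaves of $M_0$ onto the $\sigma(S)$-leaves of $M_1$.
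\end{Lemma}

\begin{proof}
Let $\Lambda\leq\Gamma_0^k\times\Z^j$ be of finite index. We first describe the two projections of $\Lambda$ intrinsically. Being torsion-free, $\pr_1(\Lambda)$ embeds as a cocompact lattice in the adjoint group $\mathrm{PSp}_4(\R)^k$, so its centre is trivial by Borel's density theorem. Hence $\pr_1(\Lambda)$ is the quotient of $\Lambda$ by its centre. The kernel of $\pr_2|_\Lambda$ is a lattice in $\mathrm{Sp}_4(\R)^k$. It has property (T), and therefore finite abelianisation. Hence $\pr_2$ induces an isomorphism $H_1(\Lambda;\R)\cong\R^j$.

Now let $\alpha\colon\Lambda_0\to\Lambda_1$ be the isomorphism induced by the given homotopy equivalence. By the above it induces an isomorphism $\pr_1(\Lambda_0)\to\pr_1(\Lambda_1)$. By Mostow rigidity \cite{Mostow} the two values of $k$ agree, and this isomorphism is conjugation by an isometry $\psi$ of $D^k$. Likewise the two values of $j$ agree, and there is an $A\in\mathrm{GL}_j(\R)$ with $\pr_2\circ\alpha=A\circ\pr_2$.

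The map $\psi\times A$ is $\alpha$-equivariant, so it descends to a diffeomorphism $\varphi\colon M_0\to M_1$. As $M_1$ is aspherical, $\varphi$ lies in the given homotopy class. Finally, $\psi$ permutes the irreducible factors of $D^k$, which defines $\sigma$.
\end{proof}

The second property concerns the space $\widetilde{\TOP}(M)$ of block homeomorphisms. The \emph{block Borel conjecture} for a closed aspherical manifold $M$ asserts that the map from $\widetilde{\TOP}(M)$ to the space of homotopy self-equivalences of $M$ is a weak equivalence. In dimensions at least five it follows from the Farrell--Jones conjectures, see \cite[Proposition 5.1.1]{HLLR}, and for non-positively curved $M$ it goes back to \cite{FJ93}. We only need injectivity on path components, which reads as follows.

\begin{Thm}[Farrell--Jones]\label{FJ}
Let $M$ be a closed Riemannian manifold of non-positive sectional curvature and dimension at least five. If a homeomorphism $g\colon M\to M$ is homotopic to the identity, then there is a homeomorphism of $M\times[0,1]$ which is the identity on $M\times\{0\}$ and equals $g$ on $M\times\{1\}$.
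\end{Thm}

\subsection{The class of a smooth manifold}

\begin{Prop}\label{invariance}
Let $N$ be a smooth manifold and let $f\colon N\to M$ be a homeomorphism to a standard manifold. Then
\[\eps_p(N):=f^*\eps_p(N,f)\in H^{2d}(N;\F_p)\]
is independent of $M$ and $f$. For every smooth finite covering $q\colon N'\to N$, and in particular for every diffeomorphism, we have $\eps_p(N')=q^*\eps_p(N)$.
\end{Prop}

\begin{proof}
Let $f_i\colon N\to M_i$, $i=0,1$, be homeomorphisms to standard manifolds. By Lemma \ref{Mostow} there is a diffeomorphism $\varphi\colon M_0\to M_1$ with $\varphi f_0\simeq f_1$. The homeomorphism $g=\varphi^{-1}f_1f_0^{-1}$ of $M_0$ is then homotopic to the identity. Let $G$ be the homeomorphism of $M_0\times[0,1]$ provided by Theorem \ref{FJ}.

Transport the product smooth structure of $N\times[0,1]$ along $G\circ(f_0\times\id)$. This is a concordance from $(N,f_0)$ to $(N,gf_0)$, and
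\[(N,gf_0)=(N,\varphi^{-1}f_1)=\varphi^*(N,f_1).\]
Theorem \ref{KS} gives $\eps_p(N,f_0)=\varphi^*\eps_p(N,f_1)$, and hence
\[f_0^*\eps_p(N,f_0)=(\varphi f_0)^*\eps_p(N,f_1)=f_1^*\eps_p(N,f_1).\]

For the second assertion, lift $f$ to a homeomorphism $f'\colon N'\to M'$, where $M'$ is the corresponding finite cover of $M$. Then $M'$ is standard and $(N',f')$ is the pullback of $(N,f)$, so Theorem \ref{KS} (i) applies.
\end{proof}

\section{Examples and questions}\label{sec:examples}

We now assemble the examples. It costs no more effort to construct a whole family of smoothings, indexed by hypergraphs, than a single one.

\subsection{Smoothings indexed by hypergraphs}

Let $X$ and $u$ be as in Proposition \ref{spherical}, let $k\geq d$ and $j\geq0$, and put
\[M=X^k\times T^j.\]
Write $u_i\in\pi_s^2(M)$ for the pullback of $u$ from the $i$-th factor, and $x_i=h_p(u_i)$. Given a set $\cH$ of $d$-element subsets of $\{1,\dots,k\}$, define
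\[v_\cH=\sum_{S\in\cH}\ \prod_{i\in S}u_i\in\pi_s^{2d}(M),\qquad
y_\cH=h_p(v_\cH)=\sum_{S\in\cH}\ \prod_{i\in S}x_i.\]
By Proposition \ref{realisation} there is a smoothing $(N_\cH,f_\cH)$ of $M$, with $N_\cH$ PL homeomorphic to $M$, such that
\[\eps_p(N_\cH)=f_\cH^*(y_\cH).\]
For $\cH=\emptyset$ we take $(M,\id)$.

The next lemma says that $\cH$ can be read off in any finite cover.

\begin{Lemma}\label{leaves}
Let $q\colon M'\to M$ be a finite covering, let $S$ have $d$ elements, and let $L\subseteq M'$ be an $S$-leaf. Then $q^*(y_\cH)|_L\neq0$ if and only if $S\in\cH$.
\end{Lemma}

\begin{proof}
The map $q$ restricts to a finite covering from $L$ to a slice $X^S\times\{*\}$ of $M$. On this slice $x_i$ vanishes for $i\notin S$. Since all members of $\cH$ have $d$ elements, $y_\cH$ restricts to zero if $S\notin\cH$, and to the cross product of $d$ copies of $h_p(u)$ if $S\in\cH$. That product is persistent by Proposition \ref{spherical} and Lemma \ref{products}.
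\end{proof}

\begin{Thm}\label{hypergraphs}
If $N_{\cH_0}$ and $N_{\cH_1}$ are smoothly commensurable, then some permutation of $\{1,\dots,k\}$ carries $\cH_0$ to $\cH_1$. Consequently the smoothings of $X^k\times T^j$ represent at least $2^{\binom kd}/k!$ smooth commensurability classes.
\end{Thm}

\begin{proof}
Let $g\colon N_0'\to N_1'$ be a diffeomorphism between finite covers of $N_{\cH_0}$ and $N_{\cH_1}$. Let $q_i\colon M_i'\to M$ be the corresponding coverings of $M$, and let $f_i'\colon N_i'\to M_i'$ be the lifts of $f_{\cH_i}$. By Proposition \ref{invariance},
\[(f_0')^*q_0^*(y_{\cH_0})=\eps_p(N_0')=g^*\eps_p(N_1')=g^*(f_1')^*q_1^*(y_{\cH_1}).\]
Apply Lemma \ref{Mostow} to $f_1'g(f_0')^{-1}$. We obtain a diffeomorphism $\varphi\colon M_0'\to M_1'$ and a permutation $\sigma$ such that $\varphi$ carries $S$-leaves onto $\sigma(S)$-leaves and
\[q_0^*(y_{\cH_0})=\varphi^*q_1^*(y_{\cH_1}).\]
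Restricting this equation to an $S$-leaf, Lemma \ref{leaves} shows that $S\in\cH_0$ if and only if $\sigma(S)\in\cH_1$.

For the last assertion, there are $2^{\binom kd}$ choices of $\cH$, and each orbit of the symmetric group has at most $k!$ elements.
\end{proof}

\begin{proof}[Proof of the main theorem]
Take $p=3$, so that $d=5$, and write $n=6k+j$ with $k\geq5$ and $0\leq j\leq5$. Let $M=X^k\times T^j$ and $N=N_\cH$ for $\cH=\{\{1,\dots,5\}\}$. Then $N$ is PL homeomorphic to $M$, and by Theorem \ref{hypergraphs} it is not smoothly commensurable with $N_\emptyset=M$. If $j=0$, then $M$ is an arithmetic quotient of $D^k$.
\end{proof}

Letting the prime grow with $k$ gives the quantitative statement of the introduction.

\begin{Cor}
Let $\delta>0$. For all sufficiently large $k$ there is a finite cover $X$ of $X_0$ such that the smoothings of $X^k$ represent at least $2^{2^{(1-\delta)k}}$ smooth commensurability classes.
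\end{Cor}

\begin{proof}
Let $p$ be the largest prime with $p^2\leq k/2$. By the prime number theorem $d/k\to\frac12$ as $k\to\infty$. Stirling's formula then gives $\binom kd=2^{k-o(k)}$. As $\log_2k!\leq k\log_2k$, the claim follows from Theorem \ref{hypergraphs}.
\end{proof}

\subsection{Geometric structures on finite covers}

Take $p=3$, let $M=X^5$, and let $N$ be the smoothing from the proof of the main theorem. The manifold $M$ is a smooth projective variety with a K\"ahler metric of non-positive sectional curvature.

\begin{Cor}
No finite cover of $N$ admits a Riemannian metric of non-positive sectional curvature, and no finite cover of $N$ admits a K\"ahler structure.
\end{Cor}

\begin{proof}
Suppose that a finite cover $N'$ carries one of these structures. After passing to a further finite cover, we may assume that $N'$ is homeomorphic to a product $Y_1\times\dots\times Y_5$ of finite covers of $X$. In both cases we show that $N'$ is diffeomorphic to this product, contradicting Theorem \ref{hypergraphs}.

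Suppose first that $N'$ is non-positively curved. Its fundamental group is a direct product with trivial centre. By the splitting theorem of Gromoll--Wolf and Lawson--Yau \cite{GW, LY}, $N'$ is therefore a Riemannian product of closed non-positively curved manifolds with fundamental groups $\pi_1(Y_i)$. Gromov's rigidity theorem \cite{BGS} says that a closed non-positively curved manifold whose fundamental group is that of a closed irreducible locally symmetric manifold of non-compact type and rank at least two is isometric to it, up to rescaling. Hence the $i$-th factor is diffeomorphic to $Y_i$.

Now suppose that $N'$ is K\"ahler. By Eells--Sampson \cite{ES} there is a homotopy equivalence $g=(g_i)\colon N'\to\prod_iY_i$ whose components are harmonic. It has degree $\pm1$, so its differential is invertible at some point, and there each $g_i$ is a submersion. Siu \cite{Siu} proved that a harmonic map from a compact K\"ahler manifold to a compact quotient of an irreducible classical bounded symmetric domain of complex dimension at least two is holomorphic or antiholomorphic if it is a submersion at some point. After conjugating the complex structure of some of the $Y_i$, we may thus assume that $g$ is holomorphic.

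A compact analytic subset of positive dimension in a K\"ahler manifold is homologically non-trivial, so $g$ contracts no such subset. It is therefore a finite holomorphic map of degree one between complex manifolds, and hence biholomorphic.
\end{proof}

\subsection{Open questions}\label{questions}

We used products for two purposes: to obtain persistent classes of high degree, and to keep each factor small enough for Proposition \ref{spherical}.

\begin{Question}
Is there an irreducible closed locally symmetric manifold of non-compact type with a smoothing that remains exotic in every finite cover?
\end{Question}

In rank one, Proposition \ref{good} shows that such a smoothing in dimension at least five would force the lattice not to be good in the sense of Serre.

\begin{Question}
Are homeomorphic closed Riemannian manifolds of negative sectional curvature, of dimension at least five, always smoothly commensurable?
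\end{Question}

All our examples are PL standard. The PL structures on $M$ are classified by $H^3(M;\Z/2)$, whereas the persistent classes constructed here have even degree.

\begin{Question}
Does some closed locally symmetric manifold of non-positive curvature have a PL structure that remains exotic in every finite cover?
\end{Question}

\end{document}
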